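\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\U{\mathcal U}
\def\PP{\mathbb P}
\def\PGL{\operatorname{PGL}}
\def\GL{\operatorname{GL}}
\def\DCF{\operatorname{DCF}}
\def\dcl{\operatorname{dcl}}
\def\acl{\operatorname{acl}}
\def\tp{\operatorname{tp}}
\def\stp{\operatorname{stp}}
\def\aut{\operatorname{Aut}}
\def\RM{\operatorname{RM}}
\def\Fix{\operatorname{Fix}}
\def\nmdeg{\operatorname{nmdeg}}

\title[Nonminimality over strongly minimal sets]{Over an abstract strongly minimal set the degree of nonminimality is at most~$3$}
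\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p\in S(A)$ be a stationary type of Lascar rank at least~$2$ in a stable theory, nonorthogonal to a strongly minimal set that is defined over $\acl(A)$ and has infinitely many points there.
It is shown that $p$ has a nonalgebraic forking extension over three of its realisations.
Three is optimal, and two suffice unless the strongly minimal set interprets a field of Morley rank greater than~$1$ or a counterexample to the Cherlin--Zilber conjecture.
The main step is that a group of finite Morley rank acting definably on an infinite set has infinitely many orbits on quadruples.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Freitag and Moosa~\cite{FM} introduced the {\em degree of nonminimality} to count the realisations of a type that must be named before its failure to be minimal becomes visible.
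We recall the definition, working in a sufficiently saturated model $\U$ of a stable theory $T=T^{\operatorname{eq}}$.

\begin{definition}
Let $p\in S(A)$ be stationary.
When $U(p)>1$, we write $\nmdeg(p)$ for the smallest $d$ such that $p$ has a nonalgebraic forking extension to a set obtained by adjoining $d$ of its realisations to $A$.
Otherwise $\nmdeg(p)=0$.
\end{definition}

Freitag, Jaoui and Moosa~\cite{FJM} proved that $\nmdeg(p)\leq 2$ for finite rank types in $\DCF_0$.
In its general form~\cite[Theorem~3.1(a)]{FJM}, their theorem applies when $T$ is totally transcendental, eliminates $\exists^\infty$, and has each non locally modular minimal type nonorthogonal to an $A$-definable pure algebraically closed field.
The number~$2$ cannot be lowered, so what is left to improve is the scope.
The pure field is essential to their argument: it makes the binding groups algebraic, and so brings in Knop's classification~\cite{Knop} of multiply transitive algebraic groups.

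With an abstract minimal set in place of the field, the best bound we know of is $U(p)+2$, from~\cite[Theorem~B]{FM}, and it is conditional on the Borovik--Cherlin conjecture.
Karhum\"aki and Ramsey~\cite{KR} have recently proved that conjecture in algebraically closed fields, and deduced it in general from the Cherlin--Zilber conjecture.
On the other hand, Baldwin, Freitag and Mutchnik~\cite{BFM} showed that with no hypothesis at all the degree of nonminimality is unbounded, even for rank~$2$ types in almost strongly minimal theories.
Here we obtain an unconditional and absolute bound that assumes nothing about the geometry of the minimal set.

\begin{thmA}
Suppose $T$ is stable and $p\in S(A)$ is stationary.
Suppose $p$ is nonorthogonal to a strongly minimal set $D$, defined over $\acl(A)$, with $D\cap\acl(A)$ infinite.
Then $\nmdeg(p)\leq 3$.
Moreover, $\nmdeg(p)\leq 2$ unless the structure induced on $D$ interprets an algebraically closed field of Morley rank $U(p)>1$, or an infinite simple group that is not algebraic.
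\end{thmA}

The value $3$ is attained (Example~\ref{sharp}).
A pure algebraically closed field interprets neither kind of exception, so we recover the bound of~\cite{FJM}, now for stable $T$ and without elimination of $\exists^\infty$.
See Section~\ref{general}, where we also replace the conditional bound $U(p)+2$ of~\cite{FM} by an unconditional~$4$.

The role of Knop's classification is taken over by the following theorem.

\begin{thmB}
A group of finite Morley rank acting definably on an infinite set $\Omega$ has infinitely many orbits on $\Omega^4$.
In particular, the action is not $4$-transitive.
\end{thmB}

This too is optimal, as $\PGL_2$ is $3$-transitive on $\PP^1$.
Knop excluded $4$-transitivity for algebraic groups, and finiteness of the number of orbits on powers of flag varieties is studied in~\cite{Dev}.
Borovik and Deloro~\cite[\S3]{BD} record that no analogue of Knop's results was available in finite Morley rank.
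The bound of Borovik and Cherlin~\cite{BC} concerns {\em generic} transitivity, and grows with the rank of $\Omega$.
What we gain by counting all orbits is a hypothesis that passes to centralisers acting on fixed point sets, and so supports an induction.

\begin{remark}
Several ideas are borrowed.
The reduction in Section~\ref{reduction} is adapted from~\cite{FM} and~\cite{FJM}, and the use of a projective line at the end of the proof of Theorem~A comes from~\cite{FJM}.
Lemma~\ref{witt} is a version of Witt's lemma on multiply transitive groups.
Playing $2$-tori against the symmetric group induced on a generic tuple is the method of~\cite{BC}.
The two commuting involutions in the proof of Theorem~B go back to the arguments of Jordan, Tits and Hall on sharply $4$-transitive groups; see~\cite{Hall}.
\end{remark}

\bigskip
\section{Reduction to the binding group}
\label{reduction}

\noindent
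Let $p\in S(A)$ be stationary with $\nmdeg(p)>1$, and nonorthogonal to a strongly minimal set $D$ defined over $\acl(A)$.
Extending $p$ to $\acl(A)$ does not change its degree of nonminimality, so we take $A=\acl(A)$.
In this section we assume only:
\begin{itemize}
\item[(E)] every element of $\dcl(A\cup D)$ is interalgebraic over $A$ with a tuple from $D$.
\end{itemize}
This holds whenever $D\cap A$ is infinite~\cite[Lemma~8.4.11]{TZ}.

Let $a\models p$.
By nonorthogonality there is $b\in\dcl(Aa)\setminus A$ whose type over $A$ is $D$-internal~\cite[\S7.4]{GST}.
As $\nmdeg(p)>1$ we have $a\in\acl(Ab)$, by~\cite[Lemma~3.2]{FM}.
Interalgebraic types have the same degree of nonminimality~\cite[Lemma~3.1]{FM}, so we may assume that $p$ itself is $D$-internal.

Over additional parameters, a $D$-internal definable set is in definable bijection with a set interpretable in $D$.
On such sets Morley rank is therefore finite, definable in families, and equal to $U$-rank.
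Put $n:=U(p)\geq 2$ and $\Omega:=p(\U)$, and let $G:=\aut_A(p/D)$ be the binding group.
It is type-definable and $D$-internal~\cite[\S7.4]{GST}, and hence is a definable group of finite Morley rank.
Write $p^{(k)}$ for the type of $k$ independent realisations of $p$.
If $p^{(k)}$ is weakly orthogonal to $D$ then $G$ is transitive on its realisations.
When this holds for $k=1$, the set $\Omega$ is definable, of Morley rank $n$ and degree~$1$, and the action $(G,\Omega)$ is interpretable in $D$.

\begin{lemma}
\label{weak}
Suppose $\nmdeg(p)>d\geq 1$.
Then $p^{(d)}$ is weakly orthogonal to $D$.
If $D\cap A$ is infinite then so is $p^{(d+1)}$.
\end{lemma}

\begin{proof}
Suppose $k\geq 0$ is least such that $p^{(k+1)}$ is not weakly orthogonal to $D$, and let $(\bar a,b)\models p^{(k+1)}$.
By stable embeddedness, $\dcl(A\bar ab)\cap\dcl(A\cup D)$ is not contained in $A$.
So (E) provides $c\in D\cap\acl(A\bar ab)$ with $c\notin A$.
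By the choice of $k$ we have $c\notin\acl(A\bar a)$, whence $U(b/A\bar ac)=n-1>0$.
The nonforking extension of $\stp(b/A\bar ac)$ to $\acl(A\bar ab)$ is then a nonalgebraic forking extension of $p$.
Thus $\nmdeg(p)\leq k+1$, and so $k\geq d$.
This is the first assertion.

Suppose that $k=d$ and $D\cap A$ is infinite.
Choose $\phi(x,\bar a,c)\in\tp(b/A\bar ac)$ defining a subset of $\Omega$ of rank $n-1$.
The set of $c'\in D$ for which $\phi(x,\bar a,c')$ defines a subset of $\Omega$ of rank $n-1$ is $A\bar a$-definable and contains $c$.
So it is cofinite, and contains a point of $A$.
This gives an extension of $p$ to $A\bar a$ of rank $n-1$, contradicting $\nmdeg(p)>d$.
\end{proof}

\begin{lemma}
\label{cofinite}
Suppose $\nmdeg(p)>d\geq 1$ and $p^{(d+1)}$ is weakly orthogonal to $D$.
Then $G^\circ$ is transitive on $\Omega$, and the stabiliser in $G^\circ$ of any tuple of at most $d$ points has a cofinite orbit.
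In particular, $G^\circ$ has finitely many orbits on $\Omega^{d+1}$.
\end{lemma}

\begin{proof}
Let $\bar a$ be such a tuple, possibly empty, and let $\bar e$ be a maximal independent subtuple.
By weak orthogonality, the points of $\Omega$ independent from $\bar e$ over $A$ form a single orbit $O$ of $G_{\bar e}$.
Since $\nmdeg(p)>d$, the definable set $\Omega\setminus O$ lies in $\acl(A\bar e)$, and so is finite.
It contains the entries of $\bar a$.
The group $(G_{\bar e})^\circ$ fixes this finite set pointwise, and is transitive on $O$ because $O$ has Morley degree~$1$.
This proves the first statement, and the second follows by induction on the length of tuples.
\end{proof}

\bigskip
\section{Groups with finitely many orbits}

\noindent
In this section all groups and actions are definable in a structure of finite Morley rank, except that Sylow $2$-subgroups and $2$-tori need not be definable.
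A {\em $2$-torus} is a divisible abelian $2$-group, and a {\em decent torus} is the definable hull of a divisible abelian torsion group.
A {\em $2$-unipotent} group is a definable connected nilpotent $2$-group of bounded exponent.
If it is nontrivial then it has a nontrivial definable connected elementary abelian subgroup.
A group has {\em $2^\perp$ type} if it has no nontrivial $2$-unipotent subgroup.
We will use the following results.

\begin{fact}
\label{facts}
Let $G$ be a group of finite Morley rank.
\begin{itemize}
\item[(a)]
The Sylow $2$-subgroups of $G$ are conjugate, and each is a finite extension of a central product of a $2$-unipotent group and a $2$-torus of finite Pr\"ufer rank~\cite[Corollary~6.22 and Theorem~10.11]{BN}.
Hence the maximal $2$-tori are conjugate, as are the maximal $2$-unipotent subgroups.
\item[(b)]
If $H\trianglelefteq G$ is definable then Sylow $2$-subgroups of $G$ map onto Sylow $2$-subgroups of $G/H$~\cite{PW}.
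In particular $2^\perp$ type passes to quotients.
\item[(c)]
If $G$ is connected of $2^\perp$ type then each $2$-element of $G$ lies in a $2$-torus~\cite[Theorem~3]{BuC}.
\item[(d)]
The maximal decent tori of $G$ are conjugate~\cite{Ch}.
The centraliser of a decent torus has finite index in its normaliser~\cite[Theorem~6.16]{BN}.
\item[(e)]
If $G$ is connected then a definable automorphism of order $2$ with finitely many fixed points inverts $G$~\cite[p.~78]{BN}.
\item[(f)]
If $G$ is connected, and is faithful and definably primitive on an infinite set, then it has either a definable regular normal subgroup, or a definable infinite simple normal subgroup with trivial centraliser~\cite[Theorem~1.1]{MP}.
\item[(g)]
If $G$ is simple and not of $2^\perp$ type then it is an algebraic group over an algebraically closed field~\cite{ABC}.
\item[(h)]
If $G$ is a simple algebraic group over an algebraically closed field $K$, then $K$ and the algebraic structure of $G$ are definable in $G$~\cite[Chapter~4]{Poizat}.
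Any connected definable group of automorphisms of $G$ is inner~\cite[Theorem~8.4]{BN}.
\item[(i)]
Let $K$ be an infinite field of finite Morley rank.
In characteristic $0$, the additive group has no infinite proper definable subgroup~\cite[Corollary~3.3]{Poizat}.
In positive characteristic, every connected definable subgroup of $(K^\times)^r$ is a decent torus~\cite{Wagner}; see also~\cite[Chapter~I, \S4]{ABC}.
\end{itemize}
\end{fact}

Suppose $G$ has finitely many orbits on $\Omega^k$, where $\Omega$ is infinite of Morley degree~$1$.
Then exactly one orbit has full rank, and we call it the {\em generic orbit}.
It lies in every $G$-invariant definable subset of full rank, and it is stable under permuting coordinates.
So if $(x_1,\dots,x_k)$ is in the generic orbit then the $x_i$ are distinct, and the stabiliser of $\{x_1,\dots,x_k\}$ induces the full symmetric group on that set.

The first lemma drives all our inductions.

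\begin{lemma}
\label{witt}
Suppose $G$ has finitely many orbits on $\Omega^k$, and $X\leq G$ is
\begin{itemize}
\item[(i)] a subgroup of order $2$, with $G$ of $2^\perp$ type, or
\item[(ii)] a decent torus, or
\item[(iii)] a maximal $2$-unipotent subgroup.
\end{itemize}
Then, for each definable $H\leq G$, the conjugates of $X$ contained in $H$ fall into finitely many $H$-conjugacy classes.
Moreover, $N_G(X)$ has finitely many orbits on $\Fix(X)^k$.
\end{lemma}

\begin{proof}
In case (i), let $S$ be a Sylow $2$-subgroup of $H$ and $R\trianglelefteq S$ its $2$-torus of finite index.
If $s\in S$ is an involution then every involution of $sR$ lies in $sR^-$, where $R^-$ is the group of elements of $R$ inverted by $s$.
For $t,r\in R^-$ we have $(st)^r=str^2$, and the squares have finite index in $R^-$.
So $S$, and hence $H$, has finitely many classes of involutions.

In case (ii), extend a maximal decent torus of $H$ to a maximal decent torus $S$ of~$G$.
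By Fact~\ref{facts}(d) it suffices to see that $S$ contains only finitely many conjugates of $X$.
If $Y$ and $Y^g$ are two of them, then $S$ and $S^g$ are conjugate in $C_G(Y^g)$.
So $Y$ and $Y^g$ are conjugate under $N_G(S)$, which induces a finite group on $S$.

Case (iii) is immediate from Fact~\ref{facts}(a).

Now fix $\bar x\in\Fix(X)^k$ and let $H=G_{\bar x}$.
If $g\bar x\in\Fix(X)^k$ then $g^{-1}Xg\leq H$, and the $H$-class of $g^{-1}Xg$ determines the $N_G(X)$-orbit of $g\bar x$.
So each $G$-orbit meets $\Fix(X)^k$ in finitely many $N_G(X)$-orbits.
\end{proof}

Statements like the next one are familiar from the analysis of even and mixed type groups in~\cite{ABC}.
We give a proof of the form we need.

\begin{lemma}
\label{unip}
Suppose $G=NQ$ is connected, where $N$ is a definable normal subgroup of $2^\perp$ type and $Q$ is a definable connected elementary abelian $2$-subgroup.
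Then $Q$ is central in $G$.
\end{lemma}

\begin{proof}
We use induction on $\RM(G)$.
Note that $G/N$ is abelian, and that $N$ meets every $2$-unipotent subgroup in a finite group.

Let $Z=Z(G)$.
It suffices to show that the image of $Q$ is central in $G/Z$.
For then, given $u\in Q$, the map $x\mapsto[u,x]$ is a homomorphism $G\to Z\cap N$ whose image is connected of exponent at most $2$, and hence trivial.
If $Z$ is infinite then induction applies to $G/Z$, while if $Z$ is finite then $G/Z$ is centreless.
So we may assume $Z=1$, and, toward a contradiction, $Q\neq1$.

Observe that an element $y$ normalising $Q$ must centralise it, since $[Q,y]$ is a connected subgroup of the finite group $Q\cap N$.
We deduce:
\begin{itemize}
\item[($*$)] if $x\neq 1$ centralises $Q$, then $Q$ is central in $C_G(x)$ and contains every $2$-unipotent subgroup of $C_G(x)$.
\end{itemize}
Indeed, $Q$ is central in $C_G(x)^\circ$ by induction.
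If $P\leq C_G(x)$ is $2$-unipotent then so is $PQ=(PQ\cap N)Q$.
As $PQ\cap N$ is finite, $PQ=Q$.
Thus $Q$ is normal in $C_G(x)$, and so central.

Choose nontrivial $u,v\in Q$ with $uv\notin N$, and let $g\in G$ be arbitrary.
The element $uv^g$ has order $2$ modulo $N$, so its definable hull contains an involution $w$, by Fact~\ref{facts}(b).
Both $u$ and $v^g$ invert this hull, and so commute with $w$.
By ($*$) applied to $u$ and to $v$, the involution $w$ centralises $Q$ and $Q^g$.
By ($*$) applied to $w$, we get $Q^g=Q$.
So $Q$ is normal in $G$, hence central, which is the desired contradiction.
\end{proof}

\begin{lemma}
\label{regular}
A group $G$ acting by automorphisms on an infinite group $N$ has infinitely many orbits on $N^2$.
\end{lemma}

\begin{proof}
Take a counterexample with $\RM(N)$ minimal.
We may assume that $N$ is connected and the action is faithful.
If $X\neq1$ is as in Lemma~\ref{witt}, then $C_N(X)$ has smaller rank than $N$ and $N_G(X)$ has finitely many orbits on $C_N(X)^2$.
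So $C_N(X)$ is finite.

Suppose $G$ has a nontrivial maximal $2$-unipotent subgroup $Q$.
By Lemma~\ref{unip} and faithfulness, $N$ is not of $2^\perp$ type.
Let $P\geq Q$ be a maximal $2$-unipotent subgroup of $N\rtimes Q$.
By Fact~\ref{facts}(a), $P\cap N$ is infinite.
Being normal in the connected nilpotent group $P$, it meets $Z(P)$ in an infinite group.
So $C_N(Q)$ is infinite, a contradiction.

Hence $G$ has $2^\perp$ type, and every involution of $G$ inverts $N$ by Fact~\ref{facts}(e).
Let $(x,y)$ be in the generic orbit.
By Fact~\ref{facts}(b), some $2$-element $h\in G$ swaps $x$ and $y$.
The involution in $\langle h\rangle$ inverts $N$ and acts nontrivially, so $N$ is abelian and not of exponent $2$.
That involution sends $x$ to $x$ or to $y$, so $x^2=1$ or $xy=1$.
Neither can hold on the generic orbit.
\end{proof}

Next we treat simple algebraic groups.
For closed point stabilisers the following can be extracted from the literature; compare~\cite{FM} and~\cite{KR}.
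Here the field may carry extra structure, so closedness has to be proved.

\begin{lemma}
\label{algebraic}
Let $G$ be a simple algebraic group over $K$, let $M$ be a maximal proper definable subgroup, and suppose $G$ has finitely many orbits on $\Omega^3$, where $\Omega=G/M$.
Then $M$ is parabolic.
Moreover, $\Omega$ is definably isomorphic to an orbit of $G$ in a projective representation over $K$, and that orbit contains a projective line.
\end{lemma}

\begin{proof}
Note first that $M$ is Zariski closed as soon as it contains a nontrivial connected closed subgroup.
For the $M$-conjugates of that subgroup generate a closed subgroup of $M$, whose normaliser is closed, proper, and contains $M$.

We check that $M$ is closed when $\operatorname{char}K=0$.
If $M$ has a nontrivial unipotent element then it contains a one-parameter unipotent subgroup, by Fact~\ref{facts}(i), and we are done.
Otherwise the unipotent radical $U$ of a Borel subgroup $B$ acts freely on $\Omega$.
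Let $k=\RM(K)$, let $m=\dim U$, and let $r$ be the Lie rank.
Then
$$3mk\leq 3\RM(\Omega)\leq\RM(G)=(2m+r)k.$$
So $m\leq r$, which forces $G=\PGL_2(K)$ and $\RM(\Omega)=k$.
Now $M\cap B$ has rank at least $k$ and embeds in $B/U$.
As a commutative group of semisimple elements of $B$ it lies in a maximal torus, and by rank it is that torus.
Again $M$ is closed.

\begin{claim}
\label{torus}
Let $H$ be a connected reductive group over $K$, and $L$ a definable subgroup with finitely many double cosets.
Assume $L$ is closed if $\operatorname{char}K=0$.
Then $L$ contains a maximal torus of $H$.
\end{claim}

\begin{proof}[Proof of the claim]
We use induction on $\dim H$.
Suppose $L$ contains a decent torus $S$ that is not central in $H$.
Unipotent groups have no divisible torsion, so the Zariski closure of $S$ is a torus.
Hence $C=C_H(S)$ is a proper connected reductive subgroup containing a maximal torus of $H$.
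By Lemma~\ref{witt} and Fact~\ref{facts}(d), applied to the action on $H/L$, the group $L\cap C$ has finitely many double cosets in $C$.
We conclude by induction.

So suppose every decent torus of $L$ lies in $Z=Z(H)$.
In characteristic $0$, all algebraic tori of $L$ are then central, their torsion being dense.
In positive characteristic, Fact~\ref{facts}(i) shows that $L\cap\Theta$ is finite modulo $Z$ for each maximal torus $\Theta$ of $H$, and its size modulo $Z$ is bounded as the $\Theta$ form a definable family.
A fixed power of every element of $H$ is semisimple, so $LZ/Z$ has bounded exponent.
In either case the Zariski closure of $LZ/Z$ contains no nontrivial torus, and so has unipotent identity component.

A finite index subgroup of $L$ therefore lies in $ZU$, for some Borel subgroup $\Theta U$ of $H$.
So $ZU$ has finitely many double cosets.
As $\Theta$ normalises $ZU$ and meets it in $Z$, the group $\Theta/Z$ is finite.
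Thus $H$ is a torus, $L$ has finite index, and $L=H$.
\end{proof}

By the claim, $M$ contains a maximal torus $\Theta$ of $G$, and so is closed in every characteristic.
Hence $M$ is parabolic or $M^\circ$ is reductive~\cite[Theorem~30.4]{Hum}.
In the latter case there is a root $\alpha$ such that $M$ contains neither root group $U_{\pm\alpha}$.
Let $S$ be the definable hull of the torsion of $(\ker\alpha)^\circ$, so that $C:=C_G(S)=\langle\Theta,U_\alpha,U_{-\alpha}\rangle$.
Then $(M\cap C)^\circ=\Theta$.
So $C$ has a $2$-dimensional orbit in $\Fix(S)$, on which it acts through the $3$-dimensional group $C/(\ker\alpha)^\circ$.
There are then infinitely many $C$-orbits on $\Fix(S)^2$, contrary to Lemma~\ref{witt}.

So $M$ is the maximal parabolic subgroup attached to a simple root $\alpha$.
Let $V$ be the irreducible module, for the simply connected cover of $G$, whose highest weight is the corresponding fundamental weight.
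Then $M$ is the stabiliser in $G$ of the highest weight point $v\in\PP(V)$.
The highest weight vector generates the natural $2$-dimensional module for $\langle U_\alpha,U_{-\alpha}\rangle$, so the orbit of $v$ contains a line.
\end{proof}

\begin{proposition}
\label{structure}
Suppose $G$ is connected and transitive on an infinite set $\Omega$, with finitely many orbits on $\Omega^3$.
Then $\Omega$ has an infinite definable $G$-equivariant quotient $\overline\Omega$ such that the group $\overline G$ induced on it satisfies one of the following:
\begin{itemize}
\item[(i)]
$\overline G$ is a simple algebraic group over a field $K$, and $\overline\Omega$ is an orbit, containing a line, in a projective representation of $\overline G$ over $K$;
\item[(ii)]
$\overline G$ is centreless of $2^\perp$ type, and has a definable infinite simple normal subgroup that is not algebraic.
\end{itemize}
\end{proposition}

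\begin{proof}
A point stabiliser has finitely many double cosets, and so lies in a maximal proper definable subgroup $M$.
Let $\overline\Omega=G/M$, which is infinite as $G$ is connected.
Then $\overline G$ is definably primitive, with finitely many orbits on $\overline\Omega^3$.
If it had a definable regular normal subgroup $N$, a point stabiliser would have finitely many orbits on $N^2$ by conjugation, contradicting Lemma~\ref{regular}.
So Fact~\ref{facts}(f) gives a definable infinite simple $N\trianglelefteq\overline G$ with trivial centraliser.

If $N$ is algebraic then $\overline G=N$ by Fact~\ref{facts}(h), and Lemma~\ref{algebraic} gives (i).
Otherwise $N$ has $2^\perp$ type by Fact~\ref{facts}(g).
By Lemma~\ref{unip}, every definable connected elementary abelian $2$-subgroup of $\overline G$ centralises $N$, and so is trivial.
This gives (ii).
\end{proof}

\bigskip
\section{The proofs}

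\noindent
We begin with Theorem~B.
Suppose $(G,\Omega)$ is a counterexample with $\RM(G)$ minimal.
Passing to $G^\circ$, to an infinite orbit, and then to the quotient given by Proposition~\ref{structure}, we may assume that $(G,\Omega)$ is itself connected, faithful and transitive, and satisfies (i) or (ii) there.
Case (i) is impossible, since quadruples on the line with different cross-ratios lie in different orbits.
So $G$ is centreless of $2^\perp$ type.

Let $i\in G$ be an involution.
Then $C_G(i)$ has smaller rank than $G$, and has finitely many orbits on $\Fix(i)^4$ by Lemma~\ref{witt}.
So $\Fix(i)$ is finite, by minimality.
Hence every nontrivial $2$-element has finitely many fixed points.
A divisible group acts trivially on any finite set, so:
\begin{itemize}
\item[($\dagger$)] a $2$-torus centralising a nontrivial $2$-element $t$ fixes $\Fix(t)$ pointwise.
\end{itemize}
It follows that {\em a $2$-element $t$ with an orbit of length $2$ is an involution}.
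Indeed, $t$ lies in a $2$-torus by Fact~\ref{facts}(c), so if $t^2\neq 1$ then ($\dagger$) shows that $t$ fixes $\Fix(t^2)$ pointwise.

Fix $(a,b,c,d)$ in the generic orbit, and let $H$ be its stabiliser.
Let $S$ be a Sylow $2$-subgroup of the stabiliser of the set $\{a,b,c,d\}$.
By Fact~\ref{facts}(b), $S$ induces a Sylow $2$-subgroup of the symmetric group on this set.
So, after relabelling, there are $g,g'\in S$ inducing
$$g:\ (a)(b)(c\,d)\qquad\text{and}\qquad g':\ (a\,b)(c)(d).$$

\begin{claim}
\label{notorus}
The elements $g,g'$ are commuting involutions, and $H$ contains no nontrivial $2$-torus.
\end{claim}

\begin{proof}
Let $R_0$ be the maximal $2$-torus of $S$.
It lies in $H$.
Every element of $gR_0$, $g'R_0$ or $gg'R_0$ is a $2$-element with an orbit of length $2$, and so is an involution.
Hence $g$ and $g'$ commute, and each of $g,g',gg'$ inverts $R_0$.
But then $gg'$ also centralises $R_0$, so $R_0=1$.
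The claim follows by conjugacy of Sylow $2$-subgroups.
\end{proof}

\begin{claim}
\label{invert}
Let $i,j$ be involutions with $\{a,b,c,d\}\subseteq\Fix(i)\cup\Fix(j)$.
If a $2$-torus $R$ is centralised by $i$ and normalised by $j$, then $j$ inverts $R$.
\end{claim}

\begin{proof}
The image of the endomorphism $t\mapsto tt^j$ of $R$ is a $2$-torus centralising both $i$ and $j$.
By ($\dagger$) it lies in $H$, so it is trivial by Claim~\ref{notorus}.
\end{proof}

\begin{claim}
\label{four}
Every maximal $2$-torus of $C_G(g)$ contains a Klein four-group.
\end{claim}

\begin{proof}
We first show that $C_G(g)$ has finitely many orbits on $\Omega^2$; equivalently, that $G$ has finitely many orbits on $g^G\times\Omega^2$.
Consider the equivariant map to $\Omega^4$ given by
$$(i,x,y)\mapsto(x,ix,y,iy).$$
A point of the fibre over $\bar z$ is determined by $i$, which is an involution stabilising the set of entries of $\bar z$.
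The stabiliser of that set has finitely many classes of involutions, by Lemma~\ref{witt}, and contains $G_{\bar z}$ with finite index.
So $G_{\bar z}$ has finitely many orbits on the fibre.
As $G$ has finitely many orbits on $\Omega^4$, the assertion follows.

Hence $L:=C_G(g)^\circ$ has a generic orbit on $\Omega^2$.
Take $(x,y)$ in it, so that $y\neq x$ and $y\neq gx$.
Some $2$-element $h\in L$ swaps $x$ and $y$.
Then $h$ is an involution, and $h\neq g$.
By Fact~\ref{facts}(c), $g$ lies in a $2$-torus, necessarily contained in $L$.
Being central in $L$, it lies in every maximal $2$-torus of $L$.
By Fact~\ref{facts}(c) applied to $L$, one of these also contains $h$.
They are all conjugate, so the claim follows.
\end{proof}

Let $R$ be the maximal $2$-torus of a Sylow $2$-subgroup of $C_G(g)$ containing $g'$.
By Claim~\ref{four} it contains a four-group $V$.
By Claim~\ref{invert}, $g'$ inverts $R$, and so centralises $V$.
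By ($\dagger$), $V$ fixes $a$ and $b$.

Now let $R'$ be the maximal $2$-torus of a Sylow $2$-subgroup of $C_G(g')$ containing $V$.
It is nontrivial, since $g'$ lies in a $2$-torus.
As $g'$ fixes $c$ and $d$, Claim~\ref{invert} shows that each of the three involutions of $V$ inverts $R'$.
But each is the product of the other two, and so centralises $R'$.
This contradiction proves Theorem~B.
\qed

\medskip
We turn to Theorem~A.
We may assume $\nmdeg(p)>1$, and adopt the reductions and notation of Section~\ref{reduction}.
If $\nmdeg(p)>3$ then Lemmas~\ref{weak} and~\ref{cofinite}, with $d=3$, show that $G^\circ$ has finitely many orbits on $\Omega^4$.
This contradicts Theorem~B, so $\nmdeg(p)\leq 3$.

For the ``moreover'' clause, suppose $\nmdeg(p)=3$.
The same lemmas, with $d=2$, show that $G^\circ$ is transitive, that it has finitely many orbits on $\Omega^3$, and that the stabiliser of any one or two points has a cofinite orbit.
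Apply Proposition~\ref{structure} to $(G^\circ,\Omega)$.
In case (ii), $D$ interprets an infinite simple group that is not algebraic.

In case (i), let $\ell\subseteq\overline\Omega$ be a line.
The stabiliser of two distinct points of $\ell$ preserves $\ell$, and has a cofinite orbit on $\overline\Omega$.
So $\ell$ is cofinite in $\overline\Omega$.
Every translate of $\ell$ then meets $\ell$ in infinitely many points, and so equals $\ell$.
Thus $\overline\Omega=\ell$, and $(\overline G,\overline\Omega)$ is the action of $\PGL_2(K)$ on $\PP^1(K)$.
The fibre of $\Omega\to\overline\Omega$ through a point is coinfinite and invariant under the stabiliser of that point.
It therefore misses the cofinite orbit of that stabiliser, and is finite.
Hence $\RM(K)=\RM(\Omega)=U(p)$, and $K$ is interpretable in $D$.
\qed

\bigskip
\section{Remarks on the hypotheses}
\label{general}

\noindent
The first exception in Theorem~A does occur.
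The same example shows that the word ``pure'' cannot be deleted from~\cite[Theorem~3.1(a)]{FJM}.

\begin{example}
\label{sharp}
Let $K$ be an algebraically closed field with additional structure making it of Morley rank~$2$, as constructed in~\cite{BH}.
Choose a strongly minimal $D\subseteq K$, and name by constants its defining parameters and infinitely many of its points.
By Zilber's indecomposability theorem, $K$ is $D$-internal.
Add a new sort for a $2$-dimensional $K$-vector space $V$, with no further structure.
The resulting theory has finite Morley rank, and $\GL(V)$ acts by automorphisms fixing $K$ pointwise.

It follows that $\PP(V)$ is the set of realisations of a complete type $p$ over $\emptyset$.
This type is stationary, $D$-internal, and of rank~$2$.
By $3$-transitivity, $p$ has only one nonalgebraic extension over any two realisations, which must be the nonforking one.
So $\nmdeg(p)>2$, and $\nmdeg(p)=3$ by Theorem~A.
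\end{example}

The second exception is vacuous if the Cherlin--Zilber conjecture holds.
We have not been able to remove it unconditionally; that would require classifying the $3$-transitive groups of finite Morley rank.

The examples of~\cite{BFM} show that the existence of $D$ over $\acl(A)$, with infinitely many points there, cannot simply be dropped from Theorem~A.
But suppose it holds over $\acl(A\bar a)$, where $\bar a$ consists of $k$ realisations of $p$.
Applying the theorem to the nonforking extension of $p$ gives $\nmdeg(p)\leq k+3$.
So a large degree of nonminimality can only reflect the number of realisations needed to define such a set $D$ and to make infinitely many of its points algebraic.

Finally, we state the results with hypotheses on the theory, as is done in~\cite{FM} and~\cite{FJM}.

\begin{theorem}
\label{global}
Let $T$ be stable and $A=\acl(A)$.
Suppose $\{D_i:i\in I\}$ is a family of $A$-definable strongly minimal sets such that every non locally modular minimal type is nonorthogonal to some $D_i$.
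Let $p\in S(A)$ have finite rank.
\begin{itemize}
\item[(a)] If every $D_i$ satisfies \textup{(E)} then $\nmdeg(p)\leq 4$.
\item[(b)] If every $D_i\cap A$ is infinite then $\nmdeg(p)\leq 3$.
\item[(c)] If, in addition to the hypothesis of \textup{(b)}, all infinite fields interpretable in the $D_i$ have Morley rank~$1$ and all infinite simple groups interpretable in them are algebraic, then $\nmdeg(p)\leq 2$.
\end{itemize}
\end{theorem}

\begin{proof}
If $\nmdeg(p)>1$ then $p$ is almost internal to a non locally modular minimal type~\cite[Proposition~3.3]{FM}, and so is nonorthogonal to some $D_i$.
Parts (b) and (c) now follow from Theorem~A.
For (a), suppose $\nmdeg(p)>4$ and make the reductions of Section~\ref{reduction}.
By Lemma~\ref{weak}, $p^{(4)}$ is weakly orthogonal to $D_i$.
Lemma~\ref{cofinite}, with $d=3$, then contradicts Theorem~B.
\end{proof}

Part (c) contains~\cite[Theorem~3.1(a)]{FJM}.
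Indeed, in a pure algebraically closed field every interpretable infinite field is definably isomorphic to the given one, and every interpretable infinite simple group is algebraic~\cite[Chapter~4]{Poizat}.

Part (a) covers the setting of~\cite[Theorem~B]{FM}.
There $T$ is totally transcendental, and the role of the $D_i$ is played by minimal type-definable sets over $\emptyset$ that eliminate imaginaries.
By Buechler's theorem~\cite[Chapter~2]{GST}, the non locally modular ones have Morley rank~$1$.
Up to algebraic points they are therefore strongly minimal sets satisfying (E).
So the bound $U(p)+2$ of that theorem holds without the Borovik--Cherlin conjecture, and can be replaced by $4$.
We do not know whether $4$ is attained in (a).

\end{document}
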